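\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\def\H{{\mathbb H}}
\def\R{{\mathbb R}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cT{{\mathcal T}}
\def\Free{\mathrm{Free}}
\def\Isom{\mathrm{Isom}}
\def\Ric{\mathrm{Ric}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\avg}{avg}

\begin{document}
\title{Cheeger constants and almost treeable groups}
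\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a complete Riemannian $n$-manifold with Ricci curvature at least $-K$, and let $\Gamma$ be a group of isometries acting freely and properly discontinuously. We show that if $\Gamma$ is free, or more generally almost treeable, then the bottom of the spectrum satisfies $\lambda_0(X/\Gamma)\ge \lambda_0(X)-K(1+2\log(1+n/4))$. For real hyperbolic space the logarithm can be removed. It follows that the infimum of the Cheeger constants of hyperbolic $n$-manifolds with almost treeable fundamental group lies between $n-36$ and $n-1$, and that these groups have critical exponent at most $n/2+O(\sqrt n)$. In large dimensions this turns the positive lower bound obtained by L.~Bowen for free groups, surface groups and hyperbolic $3$-manifold groups into a bound that is sharp up to an additive constant.
\end{abstract}

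\noindent{\bf Keywords}: Cheeger constant, bottom of the spectrum, treeability, hyperbolic manifold\\
{\bf MSC}: 58J50, 57S30

\tableofcontents

\section{Introduction}

For a complete connected Riemannian manifold $M$, the Cheeger constant and the bottom of the spectrum are
$$h(M)=\inf_A\frac{\area(\partial A)}{\vol(A)},\qquad \lambda_0(M)=\inf_{f}\frac{\int|\nabla f|^2}{\int f^2},$$
where $A$ ranges over smooth compact domains with $\vol(A)\le\vol(M)/2$ and $f$ over nonzero elements of $C_c^\infty(M)$. Following Bowen \cite{Bo15}, call $\Gamma<\Isom(X)$ {\em geometric} if it acts freely and properly discontinuously. For a class of groups $\cF$, let $I(X|\cF)$ be the infimum of $h(X/\Gamma)$ over the geometric groups $\Gamma$ that belong to $\cF$.

The main theorem of \cite{Bo15} states that $I(X|\cG_d)>0$ if $X$ is contractible and admits a residually finite cocompact geometric group with nonzero $d$-th $L^2$-Betti number. Here $\cG_d$ consists of the residually finite groups whose finitely generated subgroups have asymptotically vanishing lower $d$-th Betti number. Its principal application is a positive lower bound on $h(\H^n/\Gamma)$, for even $n\ge4$, when $\Gamma$ embeds in the fundamental group of a finite-volume hyperbolic $3$-manifold. The proof is by compactness and gives no value for the bound. Bowen asks what happens to $I(\H^n|\Free)$ for odd $n$ and as $n\to\infty$ \cite[Question 2]{Bo15}.

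The groups in that application have the following property, introduced by Gaboriau \cite{Ga05}.

\begin{defn}\label{defn:at}
A nonempty countable $\Gamma$-set $V$ is {\em almost treeable} if for every finite $W\subset V$ and $\epsilon>0$ there is a random forest with vertex set $V$ and $\Gamma$-invariant law in which $W$ lies in a single component with probability at least $1-\epsilon$. A countable group $\Gamma$ is {\em almost treeable} if this holds for $V=\Gamma$. Let $\cT$ be the class of almost treeable groups.
\end{defn}

The class $\cT$ contains the free groups, the surface groups and all subgroups of lattices in $\Isom(\H^3)$ \cite[\S8]{Bo15}. Our main result says that dividing by such a group changes $\lambda_0$ very little.

\begin{thm}\label{thm:main}
Let $X$ be a complete connected Riemannian manifold of dimension $n\ge2$ with $\Ric\ge-K$, where $K>0$. If $\Gamma<\Isom(X)$ is geometric and almost treeable, then
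$$\lambda_0(X)-\lambda_0(X/\Gamma)\le K\,\psi\Big(\frac n4-\frac{\lambda_0(X/\Gamma)}{K}\Big),\qquad \psi(q):=\min\{2\sqrt q,\ 1+2\log(1+q)\}.$$
In particular, $I(X|\cT)>0$ whenever $\lambda_0(X)>K(1+2\log(1+n/4))$.
\end{thm}

For comparison, Cheng's sharp upper bound \cite{Ch75} for a complete $n$-manifold with $\Ric\ge-K$ is
\begin{equation}\label{eqn:cheng}
\lambda_0\le (n-1)K/4 .
\end{equation}
Theorem \ref{thm:main} needs no lattice, no contractibility, no residual finiteness and no nonvanishing $L^2$-Betti number. When $X$ is extremal in (\ref{eqn:cheng}) the loss is a bounded multiple of $K$, and we obtain:

\begin{cor}\label{cor:hyp}
If $\Gamma<\Isom(\H^n)$ is geometric and almost treeable, with critical exponent $\delta(\Gamma)$, then
$$\lambda_0(\H^n/\Gamma)\ge\frac{(n-1)^2}{4}-(2+\sqrt5)(n-1),\qquad \delta(\Gamma)\le\frac{n-1}{2}+\sqrt{(2+\sqrt5)(n-1)}.$$
Moreover, for every $n$,
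$$n-36\le I(\H^n|\cT)\le I(\H^n|\Free)\le n-1 .$$
One has $I(\H^n|\cT)>0$ for $n\ge18$, and $I(\H^n|\cT)\ge n-10$ for all sufficiently large $n$.
\end{cor}

The bound on $\delta(\Gamma)$ also bounds the Hausdorff dimension of the conical limit set \cite{BJ97}. Neither finite generation nor geometric finiteness is assumed. Before \cite{Bo15}, uniform positive lower bounds on $\lambda_0$ were known for classical Schottky groups, by Phillips--Sarnak \cite{PS85} and Doyle \cite{Do88}.

\begin{cor}\label{cor:sym}
Let $X$ be a symmetric space of noncompact type and dimension $n$, with the metric given by the Killing form. Then $\lambda_0(X)\ge n/16$, and every geometric almost treeable $\Gamma$ satisfies
$$\lambda_0(X/\Gamma)\ge\lambda_0(X)-\tfrac12-\log(1+n/4).$$
In particular $I(X|\cT)>0$ if $n\ge50$.
\end{cor}

We deduce Theorem \ref{thm:main} from a version that allows stabilizers (Theorem \ref{thm:rel}). That version applies to every action on a tree, and it can be iterated. Let $\cT_0$ consist of the trivial group, and let $\cT_k$ consist of the groups $\Gamma$ having an almost treeable $\Gamma$-set with all stabilizers in $\cT_{k-1}$. For instance, $\cT_k$ contains the products of $k$ free groups. More generally, it contains every group that can be reduced to trivial groups by $k$ rounds of graph-of-groups decompositions.

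\begin{cor}\label{cor:hier}
If $X$ is as in Theorem \ref{thm:main} and $\Gamma\in\cT_k$ is geometric, then $\lambda_0(X/\Gamma)\ge\lambda_0(X)-kK\psi(n/4)$. There is an absolute constant $C$ such that $I(\H^n|\cT_k)\ge n-Ck\log(k+1)$ for all $n\ge 2$ and $k\ge1$.
\end{cor}

Two classical results are close to Theorem \ref{thm:main}. For amenable $\Gamma$ there is no loss at all, by Brooks \cite{Br85} and Ballmann--Matthiesen--Polymerakis \cite{BMP18}. Li and Wang \cite{LW01} proved that a complete manifold with $n\ge3$, $\Ric\ge-(n-1)$ and $\lambda_0>n-2$ has only one end of infinite volume. This bounds the loss by $K$ when $\Gamma$ is free and cocompact. A loss of order $K$ cannot be avoided: a free lattice of $\H^2$ acting on $\H^2\times\R^{n-2}$ loses $K/4$. We have not been able to settle the following.

\begin{question}
Can $\psi$ be replaced by an absolute constant in Theorem \ref{thm:main}?
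\end{question}

\begin{question}
Is $I(\H^n|\Free)\ge n-3$ for all $n$? (Equality holds for $n=3$.) Is $\delta(\Gamma)\le n/2+O(1)$ for free $\Gamma$?
\end{question}

\begin{remark}
Theorem \ref{thm:main} does not contain Bowen's theorem. It does not cover all of $\cG_d$, and it says nothing about $\H^n$ for $n\le17$.
\end{remark}

\subsection{Outline}

Lift a near-minimizer $f$ of the Rayleigh quotient of $X/\Gamma$ to $X$ and put $\rho=f^2$. The weighted manifold $(X,\rho)$ has a spectral gap $\mu$ of about $\lambda_0(X)-\lambda_0(X/\Gamma)$. If $\Gamma$ is free, then $(X,\rho)$ is tree-like and has many necks. When $\mu$ is large compared with $K$, running the heat flow on $\rho$ for time about $1/K$ multiplies the capacities of the necks by a factor exponential in $\mu/K$. This is a parabolic form of the Bochner argument of \cite{LW01}.

To exploit this, we minimize a large multiple of the energy of $\rho$ minus the energy of its heat evolution. The competitors are random densities that are $\Gamma$-invariant in law, so that cutting along necks is an admissible variation. At a minimizer cutting cannot be profitable, and therefore all necks have capacity zero. Taking medians in the tree then gives a partition of unity of arbitrarily small energy, which contradicts $\mu>0$.

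Heat flow estimates are collected in \S\ref{sec:heat}. The minimizer is constructed in \S\ref{sec:states} and its variations are computed in \S\ref{sec:var}. Theorem \ref{thm:main} is proved in \S\ref{sec:main} and the corollaries in \S\ref{sec:app}.

\section{The heat flow}\label{sec:heat}

Until the end of \S\ref{sec:main}, $X$ is as in Theorem \ref{thm:main}. Let $\Delta=\dv\nabla$ and let $P_t=e^{t\Delta}$, with kernel $p_t$. Fix $T>0$ and put
$$\beta=e^{-2KT}.$$
Fix $o\in X$ and put $w(x)=\exp(-\sqrt{nK}\dist(o,x))$. This function is integrable by Bishop's inequality. For a measure $\rho$ on $X$ write $|\rho|=\int w\,d\rho$ and $\rho_t=P_t\rho$. We identify absolutely continuous measures with their densities. The {\em Fisher information density} of $\rho=f^2$, where $0\le f\in H^1_{loc}$, is $J(\rho)=4|\nabla f|^2$. For smooth positive $\rho$ it equals $|\nabla\rho|^2/\rho$.

We use the following standard consequences of $\Ric\ge-K$; see \cite{BGL14,Gr09,LY86}.
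\begin{enumerate}
\item[(H1)] $P_t1=1$, and bounded subsolutions $u_t$ of the heat equation satisfy $u_t\le P_tu_0$.
\item[(H2)] $|\nabla P_th|\le e^{Kt}P_t|\nabla h|$ for bounded smooth $h$, and $|\nabla P_th|^2\le C(K,t)P_t(h^2)$ for bounded Borel $h$.
\item[(H3)] (Li--Yau) Positive solutions of the heat equation on $(0,\infty)\times X$ satisfy $J(u_t)-2\Delta u_t\le C(n,K,t)u_t$.
\item[(H4)] For $(t,z)$ in a compact subset of $(0,\infty)\times X$, the kernel $p_t(z,x)$, each of its derivatives in $(t,z)$, and $\nabla_xp_t(z,x)$ are $O(w(x))$.
\end{enumerate}
Here (H4) follows from the Gaussian upper bound and interior parabolic estimates, together with (H3) for $\nabla_xp$. It shows that $\rho_t$ is a smooth positive solution whenever $0<|\rho|<\infty$.

The next lemma is a form of the Li--Yau estimate with initial data. The computation is well known; compare \cite{Ni04,BBG17}.

\begin{lem}\label{lem:heat}
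Let $\rho=f^2\ne0$, where $f\ge0$ and $f,|\nabla f|\in L^2(w\,dx)$.
\begin{enumerate}
\item $J(\rho_T)\le\beta^{-1}P_TJ(\rho)$.
\item If $\int\nabla f\cdot\nabla(f\phi)\le a\int f^2\phi$ for all $0\le\phi\in C_c^\infty(X)$, then
$$J(\rho_T)-2\Delta\rho_T\le\big(4\beta a+(1-\beta)nK\big)\rho_T .$$
\end{enumerate}
\end{lem}

\begin{proof}
First let $\rho=\epsilon+f^2$ with $f\in C_c^\infty$ and $\epsilon>0$. Then $J(\rho_t)$ and $\Delta\rho_t$ are bounded for $0\le t\le T$. Bochner's formula gives
$$(\partial_t-\Delta)J(\rho_t)\le-2\rho_t|\Hess\log\rho_t|^2+2KJ(\rho_t).$$
Dropping the Hessian and using (H1) gives the first assertion. Next, expanding $|\Hess\log\rho_t+K\,\mathrm{Id}|^2\ge0$ gives
$$\rho_t|\Hess\log\rho_t|^2\ge 2KJ(\rho_t)-2K\Delta\rho_t-nK^2\rho_t .$$
Hence $H_t=J(\rho_t)-2\Delta\rho_t-nK\rho_t$ satisfies $(\partial_t-\Delta)H_t\le-2KH_t$. By (H1), $H_T\le\beta P_TH_0$. As $J(\rho)\le4|\nabla f|^2$, this implies
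\begin{equation}\label{eqn:LY}
J(\rho_T)-2\Delta\rho_T\le\beta\big(4P_T|\nabla f|^2-2\Delta\rho_T\big)+(1-\beta)nK\rho_T .
\end{equation}
Let $\epsilon\to0$ and use the density of $C_c^\infty$ in $H^1(w\,dx)$. By (H4), the first assertion and (\ref{eqn:LY}) extend to the $\rho$ of the statement.

By (H4) and a cutoff, the hypothesis of the second assertion applies to $\phi=p_T(z,\cdot)$. Thus
$$4P_T|\nabla f|^2(z)-2\Delta\rho_T(z)=4\int\nabla f\cdot\nabla(f\phi)\le4a\rho_T(z).$$
Now insert this in (\ref{eqn:LY}).
\end{proof}

\section{Invariant random densities}\label{sec:states}

In this section and the next we fix a geometric group $\Gamma$, an almost treeable $\Gamma$-set $V$, and numbers $\theta>1$ and $\epsilon>0$. Write $\Gamma_v$ for the stabilizer of $v$, and put
$$M=X/\Gamma,\qquad\lambda=\lambda_0(M),\qquad\Lambda=\inf_{v\in V}\lambda_0(X/\Gamma_v),\qquad q=\frac n4-\frac\lambda K .$$
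We identify functions on $M$ with invariant functions on $X$. Choose the following data.
\begin{itemize}
\item A smooth $\chi\ge0$ on $X$ with $\sum_\gamma\chi\circ\gamma=1$, such that $\supp\chi\to M$ is proper.
\item Compactly supported Lipschitz functions $0\le\eta_R\nearrow1$ on $M$ with $|\nabla\eta_R|\le1/R$.
\item A function $0\le f_0\in C_c^\infty(M)$ with $\int_Mf_0^2=1$ and $\int_M|\nabla f_0|^2<\lambda+\epsilon$.
\end{itemize}
The set $D=\supp\chi\cap\supp f_0\subset X$ is compact. Fix $v_0\in V$ and define probability measures on $V$ by
$$m_x=\sum_\gamma\chi(\gamma^{-1}x)\,\delta_{\gamma v_0},\qquad x\in X.$$
Then $m_{\gamma x}=\gamma m_x$. Let $W\subset V$ be a finite set with $m_x(W)=1$ for all $x$ near $D$. Let $W'\supset W$ be another finite set, to be chosen in Proposition \ref{prop:min}.

Let $\tau$ be a forest on $V$. Call $\gamma$ {\em good} if $\gamma W$ lies in one component of the forest that $\tau$ induces on $\gamma W'$. For a component $C$ of $\tau$ put
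$$Z(\tau,C)=\bigcup\{\gamma D:\ \gamma\text{ is good},\ \gamma W\subset C\},\qquad Z(\tau)=\bigcup_CZ(\tau,C).$$
The sets $Z(\tau,C)$ are closed and form a locally finite family. They are pairwise disjoint, because $m_x(C)=1$ for $x\in Z(\tau,C)$.

Let $\Omega$ be the set of pairs $\omega=(\rho,\tau)$ in which $\tau$ is a forest on $V$ and $\rho$ is a measure supported on $Z(\tau)$ with $0<|\rho|<\infty$. The group $\Gamma$ acts on $\Omega$. Let $\Omega_1=\{|\rho|=1\}$. Via $(w\rho,\tau)$, this is a closed subset of the product of the space of probability measures on $X$ (with the weak topology) and the compact space of forests. A Borel function $\Phi$ on $\Omega$ has {\em degree} $d$ if $\Phi(c\rho,\tau)=c^d\Phi(\rho,\tau)$ for all $c>0$.

\begin{defn}
A {\em state} is a nonzero finite Borel measure $\nu$ on $\Omega_1$ such that $\int\Phi(\gamma\omega)\,d\nu=\int\Phi(\omega)\,d\nu$ for all $\gamma\in\Gamma$ and all $\Phi\ge0$ of degree one.
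\end{defn}

Any measure $\nu$ on $\Omega$ with this invariance and $0<\int|\rho|\,d\nu<\infty$ determines a state with the same integrals in degree one: push $|\rho|\,d\nu$ forward under $\rho\mapsto\rho/|\rho|$. We will do this without comment.

Let $S$ be a countable $\Gamma$-set. An {\em equivariant family of degree $d$} is a family $g=(g_i(\omega,x))_{i\in S}$ of Borel functions, of degree $d$ in $\omega$, with $g_{\gamma i}(\gamma\omega,\gamma x)=g_i(\omega,x)$. When $S$ is a point we speak of an {\em invariant function}. We write $|g|^2=\sum_ig_i^2$ and $|\nabla g|^2=\sum_i|\nabla g_i|^2$. The operators $\nabla$ and $P_t$ always act on the variable $x$.

Given a state $\nu$, put
$$\la G\ra=\iint\chi(x)G(\omega,x)\,dx\,d\nu(\omega).$$
If $G\ge0$ is invariant of degree one, then $\int G\,d\nu$ is a function on $M$ and $\la G\ra$ is its integral. The {\em mass} of $\nu$ is $\la\rho\ra=\iint\chi\,d\rho\,d\nu\in(0,\infty)$. Its energies at times $0$ and $T$ are
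$$E_0(\nu)=\la J(\rho)\ra,\qquad E_T(\nu)=\la J(\rho_T)\ra .$$
Here $E_0=\infty$ unless almost surely $\rho=f^2$ with $0\le f\in H^1_{loc}$. We keep the notation $f=\sqrt\rho$. By the usual dual formula for Fisher information, and invariance, $E_0(\nu)=\int J_\chi(\rho)\,d\nu$, where
\begin{equation}\label{eqn:dual}
J_\chi(\rho)=\sup_Y\int\big(-2\dv(\chi Y)-\chi|Y|^2\big)\,d\rho
\end{equation}
and $Y$ runs over smooth vector fields compactly supported in $\{\chi>0\}$.

Since $w$ is integrable and $\log w$ is Lipschitz,
\begin{equation}\label{eqn:sum}
\sum_\gamma\sup_{\gamma D}w<\infty .
\end{equation}
If $E_0(\nu)<\infty$, then $\int J(\rho)\,d\nu$ is invariant, integrable on $M$ and supported on $\Gamma D$. By (\ref{eqn:sum}) it is integrable against $w$, so Lemma \ref{lem:heat} applies almost surely.

The first part of the next lemma is a mass transport principle, as in \cite{AL07} and \cite[\S6]{Bo15}.

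\begin{lem}\label{lem:basic}
Let $\nu$ be a state.
\begin{enumerate}
\item If $G,h\ge0$ are invariant, of degrees one and zero respectively, then $\la G\,P_th\ra=\la h\,P_tG\ra$.
\item If $g$ is an equivariant family of degree $1/2$ with $g_i(\omega,\cdot)\in H^1_{loc}$ and $\la|g|^2\ra<\infty$, then
$$\la|\nabla g|^2\ra\ge\inf_{i\in S}\lambda_0(X/\Gamma_i)\,\la|g|^2\ra .$$
\end{enumerate}
In particular $4\lambda\la\rho\ra\le E_T(\nu)\le\beta^{-1}E_0(\nu)$.
\end{lem}

\begin{proof}
The kernel $k(x,z)=p_t(x,z)\int G(\omega,x)h(\omega,z)\,d\nu$ is invariant under the diagonal action. Inserting $\sum_\gamma\chi(\gamma z)=1$ and changing variables gives $\iint\chi(x)k=\iint\chi(z)k$, which is the first assertion.

For the second, we may assume the left side is finite. The function $G_i=(\int g_i^2\,d\nu)^{1/2}$ lies in $H^1_{loc}$, is $\Gamma_i$-invariant, and satisfies $|\nabla G_i|^2\le\int|\nabla g_i|^2\,d\nu$. Summing over orbit representatives $i$, we get
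$$\la|g|^2\ra=\sum_i\int_{X/\Gamma_i}G_i^2,\qquad\la|\nabla g|^2\ra\ge\sum_i\int_{X/\Gamma_i}|\nabla G_i|^2 .$$
The assertion follows, since $C_c^\infty$ is dense in $H^1$ on a complete manifold. The last line follows by taking $g=\sqrt{\rho_T}$, and from Lemma \ref{lem:heat}(1).
\end{proof}

\begin{lem}\label{lem:remove}
Let $\nu$ be a state with $E_0(\nu)<\infty$, and let $b$ be a constant such that almost surely $J(\rho_T)-2\Delta\rho_T\le b\rho_T$ on $X$. If $0\le\phi\le1$ is invariant of degree zero, then
$$E_T(\nu)\le\big\la J\big(P_T((1-\phi)\rho)\big)\big\ra+b\la\phi\rho\ra .$$
In particular $E_T(\nu)\le b\la\rho\ra$.
\end{lem}

\begin{proof}
Put $Y=\nabla\log\rho_T$ and $u=P_T(\phi\rho)\le\rho_T$. The hypothesis says that $-2\dv Y-|Y|^2\le b$. Therefore
\begin{align*}
J(\rho_T-u)&\ge2Y\cdot\nabla(\rho_T-u)-|Y|^2(\rho_T-u)\\
&=J(\rho_T)-2Y\cdot\nabla u+|Y|^2u\ \ge\ J(\rho_T)-bu-2\dv(uY).
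\end{align*}
Multiply by $\chi\eta_R$ and integrate in $x$, then in $\omega$. The vector field $U=\int uY\,d\nu$ is invariant. It is integrable on $M$, because $\la u|Y|\ra^2\le\la\rho\ra E_T(\nu)$. Since the translates of $\chi$ sum to one, the divergence term contributes
$$2\int_XU\cdot\nabla(\chi\eta_R)=2\int_MU\cdot\nabla\eta_R=O(1/R).$$
Let $R\to\infty$ and use $\la u\ra=\la\phi\rho\ra$.
\end{proof}

\begin{prop}\label{prop:min}
For a suitable choice of $W'$, the functional $\theta E_0-E_T$ attains its minimum $\Theta$ among states of mass one with $E_0<\infty$, and
\begin{equation}\label{eqn:Theta}
\Theta\le4(\theta-1)\lambda+4\theta\epsilon .
\end{equation}
There is a minimizer for which almost every $\rho$ is supported on a single set $Z(\tau,C)$.
\end{prop}

\begin{proof}
{\em A competitor.} Given an invariant random forest $\tau$ and a component $C$, put
$$f_C=f_0\sum_{\gamma\text{ good},\ \gamma W\subset C}\chi\circ\gamma^{-1}.$$
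The expected counting measure on the nonzero pairs $(f_C^2,\tau)$ defines a state. Let $A$ be the finite set of $\gamma$ with $\gamma D\cap D\ne\emptyset$. Choose first the random forest and then $W'$ so that, with probability as close to one as we like, $AW$ lies in one component and every $\gamma\in A$ is good. On this event one $f_C$ equals $f_0$ on $\supp\chi$ and the others vanish there. In all cases $\sum_C(f_C^2+|\nabla f_C|^2)$ is bounded on $D$, independently of $\tau$ and $W'$. After normalizing, we obtain a state of mass one with $E_0<4(\lambda+\epsilon)$. Since $E_T\ge4\lambda$, the infimum satisfies (\ref{eqn:Theta}).

{\em Compactness.} By (H3) and Lemma \ref{lem:remove}, $E_T$ is bounded on the states under consideration. So $E_0$ is bounded along a minimizing sequence $\nu_j$. The mean measures $\bar\rho_j=\int\rho\,d\nu_j$ are invariant, supported on $\Gamma D$, and of mass one on $M$. By (\ref{eqn:sum}), the measures $w\bar\rho_j$ are uniformly bounded and tight. Hence so are the $\nu_j$, and we may assume they converge weakly to some $\nu$.

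The function $\int\chi\,d\rho$ is bounded and continuous on $\Omega_1$. If $\Phi$ has degree one and is bounded and continuous on $\Omega_1$, then so is $\Phi\circ\gamma$, because $\log(w\circ\gamma/w)$ is bounded and continuous. Thus $\nu$ is a state of mass one. By (\ref{eqn:dual}), $E_0(\nu)\le\liminf E_0(\nu_j)$.

By (H3) and (H4), the function $\int\chi\eta_RJ(\rho_T)\,dx$ is bounded and continuous on $\Omega_1$. By Lemmas \ref{lem:heat}(1) and \ref{lem:basic}(1), every state with $E_0<\infty$ satisfies
$$\la(1-\eta_R)J(\rho_T)\ra\le\beta^{-1}\la J(\rho)P_T(1-\eta_R)\ra\le\beta^{-1}E_0\,\sup_DP_T(1-\eta_R).$$
The supremum tends to zero as $R\to\infty$. So $E_T(\nu_j)\to E_T(\nu)$, and $\nu$ is a minimizer.

{\em One component.} Replace each $(\rho,\tau)$ by the counting measure on the nonzero pairs $(\rho|_{Z(\tau,C)},\tau)$. This changes neither the mass nor $E_0$. It does not decrease $E_T$, because $J_\chi$ is countably subadditive by (\ref{eqn:dual}).
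\end{proof}

\section{Variations of a minimizer}\label{sec:var}

From now on $\nu$ is the minimizer given by Proposition \ref{prop:min}. Put
\begin{equation}\label{eqn:mu}
\mu=\Lambda-\lambda-\frac{(1-\beta)Kq+\theta\epsilon}{\theta-\beta}.
\end{equation}
The first variation shows that the minimizer has a spectral gap of size $\mu$.

\begin{lem}\label{lem:gap}
Let $g$ be an equivariant family of degree zero, indexed by $S=V$ or $S=V\times V$. Suppose that $g(\omega,\cdot):X\to\ell^2(S)$ is locally Lipschitz, and that $|g|^2$ is bounded and Lipschitz in $x$, uniformly in $\omega$. Then
$$\la\rho|\nabla g|^2\ra\ge\mu\la\rho|g|^2\ra .$$
\end{lem}

\begin{proof}
Let $b$ be the least constant satisfying the hypothesis of Lemma \ref{lem:remove}. It exists by (H3) and the last assertion of that lemma. Put $a=(\Theta+b)/(4\theta)$.

Let $\phi\ge0$ be invariant of degree zero, and uniformly bounded and Lipschitz. For small $s>0$, replace $f$ by $(1-s\phi)f$. Up to $O(s^2)$, the new state $\nu_s$ has mass $1-2s\la\phi\rho\ra$ and satisfies
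$$E_0(\nu_s)=E_0(\nu)-8s\la\nabla f\cdot\nabla(f\phi)\ra,\qquad E_T(\nu_s)\ge E_T(\nu)-2sb\la\phi\rho\ra ,$$
the second by Lemma \ref{lem:remove}. Since $\theta E_0(\nu_s)-E_T(\nu_s)$ is at least $\Theta$ times the mass of $\nu_s$, we get
\begin{equation}\label{eqn:sub}
\la\nabla f\cdot\nabla(f\phi)\ra\le a\la f^2\phi\ra .
\end{equation}

To estimate $a$, take $\phi(\omega,x)=\sum_\gamma1_B(\gamma\omega)\phi_0(\gamma x)$, where $0\le\phi_0\in C_c^\infty(X)$ and $B\subset\Omega$ is a Borel set invariant under scaling. Unfolding the sum turns (\ref{eqn:sub}) into
$$\int_B\int_X\big(\nabla f\cdot\nabla(f\phi_0)-af^2\phi_0\big)\,dx\,d\nu\le0 .$$
Let $B$ vary, and let $\phi_0$ run through a countable dense set. We see that the hypothesis of Lemma \ref{lem:heat}(2) holds almost surely. As $b$ is least, $b\le4\beta a+(1-\beta)nK$. Using $4\theta a=\Theta+b$, (\ref{eqn:Theta}) and $nK=4\lambda+4Kq$, we obtain
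$$4(\theta-\beta)a\le\Theta+(1-\beta)nK\le4(\theta-\beta)\lambda+4(1-\beta)Kq+4\theta\epsilon .$$
That is, $a\le\Lambda-\mu$.

Each stabilizer $\Gamma_i$ with $i\in S$ lies in some $\Gamma_v$, and $\lambda_0$ does not decrease on passing to a cover. So Lemma \ref{lem:basic}(2), together with (\ref{eqn:sub}) for $\phi=|g|^2$, gives
$$\Lambda\la\rho|g|^2\ra\le\la|\nabla(fg)|^2\ra=\la\rho|\nabla g|^2\ra+\la\nabla f\cdot\nabla(f|g|^2)\ra\le\la\rho|\nabla g|^2\ra+a\la\rho|g|^2\ra .$$
\end{proof}

The gap persists along the heat flow, which makes $P_T$ a strong contraction.

\begin{lem}\label{lem:contract}
If $h=(h_e)_{e\in V\times V}$ is a nonnegative equivariant family of degree zero, then
$$\la\rho|P_Th|^2\ra\le e^{-\mu(1-\beta)/K}\la\rho_T|h|^2\ra .$$
\end{lem}

\begin{proof}
We may assume the right side is finite. Replacing $h$ by $h1_{\{|h|\le R\}}$ and using monotone convergence, we may also assume $|h|$ is bounded. For $0\le t<T$ put $k=P_{T-t}h$ and $g_e=(P_t(k_e^2))^{1/2}$. By (H2), $|k|$ and $|\nabla k|$ are uniformly bounded. By (H2) and Cauchy--Schwarz,
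$$g_e|\nabla g_e|\le e^{Kt}P_t(k_e|\nabla k_e|)\le e^{Kt}g_e\,(P_t|\nabla k_e|^2)^{1/2}.$$
So $|\nabla g|^2\le e^{2Kt}P_t|\nabla k|^2$, and Lemma \ref{lem:gap} applies to $g$.

Let $A(t)=\la\rho P_t|k|^2\ra=\la\rho|g|^2\ra$. Since $(\partial_t+\Delta)k_e^2=2|\nabla k_e|^2$, the function $A$ is locally absolutely continuous and
$$A'(t)=2\la\rho P_t|\nabla k|^2\ra\ge2e^{-2Kt}\la\rho|\nabla g|^2\ra\ge2\mu e^{-2Kt}A(t).$$
Now $A(0)=\la\rho|P_Th|^2\ra$, while $A(t)\le\la\rho P_T|h|^2\ra=\la\rho_T|h|^2\ra$ by Jensen's inequality. Integrate, using $\int_0^T2e^{-2Kt}dt=(1-\beta)/K$.
\end{proof}

For bounded $u$ put
$$P^*u=\frac{P_T(\rho u)}{\rho_T}.$$
This is the conditional expectation of $u$ at the starting point of a Brownian path with initial distribution $\rho$, given the endpoint. The second variation controls its gradient. The perturbation we use conditions $\rho$ on noisy observations of the point, an idea taken from stochastic localization \cite{El13}.

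\begin{lem}\label{lem:stable}
Let $u=(u_e)_{e\in V\times V}$ be an equivariant family of degree zero, with each $u_e(\omega,\cdot):X\to[0,1]$ smooth. Then
$$\la\rho_T|\nabla P^*u|^2\ra\le\theta\la\rho|\nabla u|^2\ra .$$
\end{lem}

\begin{proof}
Assume the right side is finite, and let $0<s<1$. Given $\omega\in\Omega_1$, sample $x$ from $w\rho$, and then sample independent signs $\sigma_e\in\{\pm1\}$ with means $su_e(\omega,x)$. Let $w\rho^\sigma$ be the conditional law of $x$ given $\sigma=(\sigma_e)$. Let $\nu_s$ be the distribution of $(\rho^\sigma,\tau)$ when $\omega$ is distributed according to $\nu$.

Suppose $w$ is replaced by a translate in this construction. Then $\rho^\sigma$ is multiplied by a scalar depending on $\sigma$, and the distribution of $\sigma$ is multiplied by the reciprocal. So integrals of degree one are unaffected. With the equivariance of $u$, this shows that $\nu_s$ is a state. It has mass one, since $\rho^\sigma$ has mean $\rho$.

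For finite $S\subset V\times V$ and $\sigma\in\{\pm1\}^S$ put $k_\sigma=\prod_{e\in S}(1+s\sigma_eu_e)$. Write $\avg$ for the uniform average over these $\sigma$. Conditioning only on the signs in $S$ produces the measure $k_\sigma\rho/|k_\sigma\rho|$ with probability $2^{-|S|}|k_\sigma\rho|$. As $S$ increases, these measures form a martingale converging to $\rho^\sigma$. Let $\Phi$ be either $J_\chi$ or $J_\chi\circ P_T$. It is a supremum of continuous linear functionals, so Jensen's inequality and Fatou's lemma give
\begin{equation}\label{eqn:mart}
{\mathbb E}_\sigma\Phi(\rho^\sigma)=\sup_S\,\avg\Phi(k_\sigma\rho).
\end{equation}
Since $\avg k_\sigma=1$, we have
\begin{align*}
\avg J(k_\sigma\rho)&=J(\rho)+\rho\avg\frac{|\nabla k_\sigma|^2}{k_\sigma}=J(\rho)+\rho\sum_{e\in S}\frac{s^2|\nabla u_e|^2}{1-s^2u_e^2},\\
\avg J(P_T(k_\sigma\rho))&=J(\rho_T)+\rho_T\avg\frac{|\nabla P^*k_\sigma|^2}{P^*k_\sigma}.
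\end{align*}
Minimality says that $E_T(\nu_s)-E_T(\nu)\le\theta(E_0(\nu_s)-E_0(\nu))$. By (\ref{eqn:mart}), for every finite $S$,
$$\Big\la\rho_T\avg\frac{|\nabla P^*k_\sigma|^2}{P^*k_\sigma}\Big\ra\le\frac{\theta s^2}{1-s^2}\la\rho|\nabla u|^2\ra .$$
The function $P^*k_\sigma=1+s\sum_{e\in S}\sigma_eP^*u_e+\cdots$ is a polynomial in $s$ with smooth coefficients. Divide by $s^2$ and let $s\to0$. Fatou's lemma gives
$$\Big\la\rho_T\sum_{e\in S}|\nabla P^*u_e|^2\Big\ra\le\theta\la\rho|\nabla u|^2\ra .$$
Finally let $S$ increase to $V\times V$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The inequality of Theorem \ref{thm:main} is the case $V=\Gamma$ of the following result.

\begin{thm}\label{thm:rel}
Let $X$ be as in Theorem \ref{thm:main}, let $\Gamma<\Isom(X)$ be geometric, and let $V$ be an almost treeable $\Gamma$-set. Then
$$\inf_{v\in V}\lambda_0(X/\Gamma_v)-\lambda_0(X/\Gamma)\le K\,\psi\Big(\frac n4-\frac{\lambda_0(X/\Gamma)}K\Big).$$
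\end{thm}

\begin{proof}
We keep the notation of \S\S\ref{sec:states}--\ref{sec:var}.

\medskip\noindent{\bf Claim.} $\displaystyle\mu\le\frac{K\log(\theta/\beta)}{1-\beta}$.

\begin{proof}[Proof of the Claim]
Suppose not. Then $\mu>0$ and $\kappa:=(\theta/\beta)e^{-\mu(1-\beta)/K}<1$. Put $Q=P_TP^*$ and $\cE(u)=\la\rho|\nabla u|^2\ra$. If $u$ is as in Lemma \ref{lem:stable}, then so is $Qu$. By (H2), Lemma \ref{lem:contract} with $h_e=|\nabla P^*u_e|$, and Lemma \ref{lem:stable},
\begin{equation}\label{eqn:Q}
\cE(Qu)\le\beta^{-1}\la\rho|P_Th|^2\ra\le\beta^{-1}e^{-\mu(1-\beta)/K}\la\rho_T|\nabla P^*u|^2\ra\le\kappa\,\cE(u).
\end{equation}

Let $C=C(\omega)$ be the component of $\tau$ for which $\rho$ is supported on $Z(\tau,C)$. Let $e=(v,v')$. If $v$ and $v'$ are adjacent in $C$, let $B_e$ be the {\em branch} at $v$ consisting of the vertices of $C$ that are closer to $v'$ than to $v$. Otherwise let $B_e=\emptyset$. Put
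$$u_e(\omega,x)=m_x(B_e).$$
If $\gamma$ is good and $\gamma W\subset C$, then $\gamma W$ lies on one side of every edge not contained in $\gamma W'$. So near $\gamma D$ all but at most $|W'|^2$ of the functions $u_e$ are constant. Their gradients are uniformly bounded on $\Gamma D$. Hence $\cE(u)<\infty$, and (\ref{eqn:Q}) gives $\cE(Q^ju)\to0$.

The operator $Q$ averages against probability measures that are absolutely continuous with respect to $\rho$. Therefore, for $j\ge1$ and every $x\in X$, we have $Q^ju_e(x)=m^j_x(B_e)$, where $m_x^j$ is the probability measure on $C$ obtained by applying $Q^j$ to $x\mapsto m_x$. By (H2), $x\mapsto m_x^j(B)$ is Lipschitz, uniformly in $B\subset C$. Define
$$\phi_v(x)=\Big(\frac34-\max_{v'}m^j_x(B_{(v,v')})\Big)_+\quad(v\in C),\qquad\phi_v=0\quad(v\notin C).$$
The maximum exists because the branches at $v$ are disjoint. The family $\phi$ has three properties.

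First, $|\phi|\ge1/4$. To see this, start at any vertex of $C$ and keep stepping into a branch of mass greater than $1/2$. This walk never backtracks. It stops, because the branches along a ray have empty intersection. At the final vertex, $\phi_v\ge1/4$.

Second, locally only finitely many $\phi_v$ are nonzero. Indeed, some finite subtree has mass greater than $3/4$ throughout a neighborhood of a given point, and there $\phi_v=0$ for every $v$ outside this subtree.

Third, $|\nabla\phi_v|^2\le\sum_{v'}|\nabla Q^ju_{(v,v')}|^2$ almost everywhere, so $|\nabla\phi|\le|\nabla Q^ju|$.

Thus Lemma \ref{lem:gap} applies to $g=\phi/|\phi|$, and
$$\mu=\mu\la\rho|g|^2\ra\le\la\rho|\nabla g|^2\ra\le16\,\cE(Q^ju).$$
Letting $j\to\infty$ contradicts $\mu>0$.
\end{proof}

Combine the Claim with (\ref{eqn:mu}) and let $\epsilon\to0$. Write $\theta=\beta+\alpha(1-\beta)$. Since $T>0$ and $\theta>1$ were arbitrary, we get
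$$\frac{\Lambda-\lambda}K\le\frac1{1-\beta}\log\Big(1+\alpha\frac{1-\beta}\beta\Big)+\frac q\alpha\qquad\text{for all }0<\beta<1,\ \alpha>1 .$$
Suppose $q>1$. Taking $\alpha=\sqrt q$ and $\beta\to1$ gives the bound $2\sqrt q$. Taking $\alpha=q$ and $\beta=1/2$ gives the bound $1+2\log(1+q)$. Otherwise (\ref{eqn:cheng}) shows that $0<q\le1$ and $(\Lambda-\lambda)/K\le q\le\psi(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the last assertion remains. Under its hypothesis, $\lambda_0(X/\Gamma)$ has a positive lower bound independent of $\Gamma$. In particular $X/\Gamma$ has infinite volume. Now use Buser's inequality $\lambda_0\le c(n)(\sqrt K\,h+h^2)$ for noncompact complete manifolds with $\Ric\ge-K$ \cite[\S7]{Bu82}.
\end{proof}

\section{Applications}\label{sec:app}

To estimate Cheeger constants up to an additive error, we need a form of Buser's inequality that is accurate when $h$ is close to $n-1$. The method is that of \cite{Bu82}; see also Agol's refinement for closed manifolds, presented in \cite{Be15}. Put $N=n-1$.

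\begin{lem}\label{lem:buser}
Let $M$ be a complete connected $n$-manifold of infinite volume with $\Ric\ge-N$. If $h(M)<N-\eta$ with $\eta>0$, then for every $R>0$
$$\lambda_0(M)\le\frac{(N-\eta e^{-2R})^2}4+\frac{\pi^2}{R^2}.$$
\end{lem}

\begin{proof}
Choose smooth compact domains $A\subset\mathrm{int}\,A'$ with $\area(\partial A)<(N-\eta)\vol(A)$. On a thin inner collar of $\partial A'$, disjoint from $A$, let $Y=-\nabla\dist(\cdot,\partial A')$. Choose a smooth function $g\le N-\eta$ that equals $N-\eta$ on $A$ and is less than $\dv Y$ on the collar. Let $E$ minimize $\mathrm{Per}(E)-\int_Eg$ among the subsets of $A'$ of finite perimeter. The minimum is negative, so $\vol(E)>0$. By the divergence theorem, deleting the part of $E$ in the collar lowers the functional by at least the integral of $\dv Y-g$ over that part. So $E$ avoids the collar and is an unconstrained local minimizer.

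Take $E$ to be closed and equal to its support, and let $d=\dist(\cdot,E)$. At a point of $E$ nearest to some exterior point, a tangent cone of $\partial E$ lies in a half-space and is therefore a hyperplane. By the regularity theory for such minimizers (see \cite{Mo03}), $\partial E$ is smooth there, with mean curvature $g\le N-\eta$.

The solution of the comparison equation $H'=N-H^2/N$, $H(0)=N-\eta$, is increasing and satisfies $(N-H)'\ge-2(N-H)$. So Laplacian comparison gives, in the sense of distributions,
$$\Delta d\le L:=N-\eta e^{-2R}\qquad\text{on }\{0<d<R\}.$$
The function $\varphi(r)=e^{-Lr/2}\sin(\pi r/R)$ solves $\varphi''+L\varphi'=-\ell\varphi$, where $\ell=L^2/4+\pi^2/R^2$. Let $r_*$ be its maximum point in $(0,R)$. Put $f=\varphi(\max\{d,r_*\})$ on $\{d\le R\}$, and $f=0$ elsewhere. Since $\varphi'(r_*)=0$ and $\varphi'\le0$ on $[r_*,R]$, we have $\Delta f\ge-\ell f$ on $\{d<R\}$. Hence $\int|\nabla f|^2\le\ell\int f^2$.
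\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
Here $K=N$ and $\lambda_0(\H^n)=N^2/4$. Write $\lambda_0(\H^n/\Gamma)=N^2/4-\xi N$, so that $q=\xi+1/4$. Theorem \ref{thm:main} gives $\xi\le\sqrt{4\xi+1}$, hence $\xi\le2+\sqrt5<4.24$. The bound on $\delta=\delta(\Gamma)$ follows, because $\lambda_0(\H^n/\Gamma)=\delta(N-\delta)$ when $\delta\ge N/2$ \cite[Theorem 2.17]{Su87}. For $N\ge17$ the lower bound on $\lambda_0$ is positive. Then $\H^n/\Gamma$ has infinite volume, and $I(\H^n|\cT)>0$ by Buser's inequality.

Suppose $h(\H^n/\Gamma)<N-35$, so that $N>35$. Apply Lemma \ref{lem:buser} with $\eta=35$ and $R=2/5$. Since $35e^{-4/5}>15.7$,
$$\frac{N^2}4-4.24N\le\lambda_0(\H^n/\Gamma)\le\frac{N^2}4-7.85N+124 .$$
This is false for $N>35$. So $h(\H^n/\Gamma)\ge n-36$. With $\eta=9$ and $R=1/50$ the upper bound becomes $N^2/4-4.3N+O(1)$, which gives $h(\H^n/\Gamma)\ge n-10$ for large $n$. Finally, $I(\H^n|\Free)\le h(\H^n)=n-1$.
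\end{proof}

\begin{remark}
The logarithm also disappears for the other rank one spaces. Consider a hyperbolic space of real dimension $n$ over a division algebra of dimension $d\in\{2,4,8\}$, with curvature in $[-4,-1]$. Then $K=n+3d-4$ and $\lambda_0(X)=(n+d-2)^2/4\ge(n-d)K/4$. The same computation gives $\lambda_0(X)-\lambda_0(X/\Gamma)\le(2+\sqrt{4+d})K$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
Here $K=1/2$ and $\lambda_0(X)=|\varrho|^2$, where $\varrho$ is the half-sum of the positive restricted roots, with multiplicity. Let $\mathfrak g$ be the Lie algebra of $\Isom(X)$. Let $\mathfrak m$ be the centralizer of a Cartan subspace in the isotropy algebra. For a compatible ordering, the half-sum of the positive roots of $\mathfrak g_{\mathbb C}$ is the orthogonal sum $\varrho+\varrho_{\mathfrak m}$. By the Freudenthal--de Vries formula its squared length is $\dim\mathfrak g/24$. The same formula gives $|\varrho_{\mathfrak m}|^2\le\dim\mathfrak m/24$, because on $\mathfrak m$ the Killing form of $\mathfrak g$ dominates that of $\mathfrak m$ in absolute value. Hence
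$$|\varrho|^2\ge\frac{\dim\mathfrak g-\dim\mathfrak m}{24}=\frac{2n-\operatorname{rank}X}{24}\ge\frac n{16}.$$
Now apply Theorem \ref{thm:main}, and note that $n/16>1/2+\log(1+n/4)$ for $n\ge50$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hier}]
The first assertion follows from Theorem \ref{thm:rel} by induction on $k$. For the second, let $\xi_k$ be the supremum of $(N^2/4-\lambda_0(\H^n/\Gamma))/N$ over geometric $\Gamma\in\cT_k$. Then $\xi_0=0$, and $\xi_k$ is nondecreasing because $\cT_{k-1}\subset\cT_k$. Theorem \ref{thm:rel} gives $\xi_k\le\xi_{k-1}+\psi(\xi_k+1/4)$. Hence
$$\xi_k\le k\big(1+2\log(\xi_k+5/4)\big),$$
so $\xi_k=O(k\log(k+1))$ uniformly in $n$.

Let $\Gamma\in\cT_k$ be geometric, and suppose $h(\H^n/\Gamma)<N-\eta$ with $\eta>0$. If the volume is finite, then $\eta<N\le4\xi_k$. Otherwise Lemma \ref{lem:buser} with $R=1$ gives $N\eta e^{-2}/4\le N\xi_k+\pi^2$. In both cases $\eta\le4e^2(\xi_k+\pi^2)$.
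\end{proof}

\begin{thebibliography}{BMP18}

\bibitem[AL07]{AL07} D. Aldous and R. Lyons, {\em Processes on unimodular random networks}. Electron. J. Probab. 12 (2007), 1454--1508.

\bibitem[BBG17]{BBG17} D. Bakry, F. Bolley and I. Gentil, {\em The Li--Yau inequality and applications under a curvature-dimension condition}. Ann. Inst. Fourier 67 (2017), 397--421.

\bibitem[BGL14]{BGL14} D. Bakry, I. Gentil and M. Ledoux, {\em Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem[BMP18]{BMP18} W. Ballmann, H. Matthiesen and P. Polymerakis, {\em On the bottom of spectra under coverings}. Math. Z. 288 (2018), 1029--1036.

\bibitem[Be15]{Be15} B. Benson, {\em Sturm--Liouville estimates for the spectrum and Cheeger constant}. Int. Math. Res. Not. (2015), 7510--7551.

\bibitem[BJ97]{BJ97} C. Bishop and P. Jones, {\em Hausdorff dimension and Kleinian groups}. Acta Math. 179 (1997), 1--39.

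\bibitem[Bo15]{Bo15} L. Bowen, {\em Cheeger constants and $L^2$-Betti numbers}. Duke Math. J. 164 (2015), 569--615. Numbering follows arXiv:1303.5963.

\bibitem[Br85]{Br85} R. Brooks, {\em The bottom of the spectrum of a Riemannian covering}. J. Reine Angew. Math. 357 (1985), 101--114.

\bibitem[Bu82]{Bu82} P. Buser, {\em A note on the isoperimetric constant}. Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 213--230.

\bibitem[Ch75]{Ch75} S.-Y. Cheng, {\em Eigenvalue comparison theorems and its geometric applications}. Math. Z. 143 (1975), 289--297.

\bibitem[Do88]{Do88} P. Doyle, {\em On the bass note of a Schottky group}. Acta Math. 160 (1988), 249--284.

\bibitem[El13]{El13} R. Eldan, {\em Thin shell implies spectral gap up to polylog via a stochastic localization scheme}. Geom. Funct. Anal. 23 (2013), 532--569.

\bibitem[Ga05]{Ga05} D. Gaboriau, {\em Invariant percolation and harmonic Dirichlet functions}. Geom. Funct. Anal. 15 (2005), 1004--1051.

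\bibitem[Gr09]{Gr09} A. Grigor'yan, {\em Heat kernel and analysis on manifolds}. Amer. Math. Soc., 2009.

\bibitem[LW01]{LW01} P. Li and J. Wang, {\em Complete manifolds with positive spectrum}. J. Differential Geom. 58 (2001), 501--534.

\bibitem[LY86]{LY86} P. Li and S.-T. Yau, {\em On the parabolic kernel of the Schr\"odinger operator}. Acta Math. 156 (1986), 153--201.

\bibitem[Mo03]{Mo03} F. Morgan, {\em Regularity of isoperimetric hypersurfaces in Riemannian manifolds}. Trans. Amer. Math. Soc. 355 (2003), 5041--5052.

\bibitem[Ni04]{Ni04} L. Ni, {\em The entropy formula for linear heat equation}. J. Geom. Anal. 14 (2004), 87--100.

\bibitem[PS85]{PS85} R. Phillips and P. Sarnak, {\em The Laplacian for domains in hyperbolic space and limit sets of Kleinian groups}. Acta Math. 155 (1985), 173--241.

\bibitem[Su87]{Su87} D. Sullivan, {\em Related aspects of positivity in Riemannian geometry}. J. Differential Geom. 25 (1987), 327--351.

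\end{thebibliography}
\end{document}
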